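\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\PE}{\mathbb P}
\newcommand{\ES}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\SI}{\mathbf{(SI)}}
\newcommand{\NF}{\mathbf{(NF)}}
\newcommand{\NI}{\mathbf{(NI)}}
\newcommand{\EX}{\mathbf{(E)}}
\newcommand{\pt}{\smallskip\noindent$\rhd$ }
\newcommand{\step}[1]{\smallskip\noindent{\sc Step #1.}}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\title{Confluence of duplicated affine recursions and application to the invariant measure in the critical case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Does the recursion $X_n=A_nX_{n-1}+B_n$ on $\R^d$, with i.i.d.\ coefficients and zero top Lyapunov exponent, have only one invariant Radon measure up to a factor? Babillot, Bougerol and Elie gave a positive answer on the line in 1997. We treat strongly irreducible invertible matrices in every dimension, through the duplicated system made of two trajectories driven by the same coefficients. We first measure the hyperplanes which separate the two trajectories and obtain a scale in which their distance is a supermartingale. We then show that, unless the maps are isometries or have a common fixed point, either the trajectories escape to infinity or their distance is negligible compared with one plus their size. No moment or proximality assumption is needed. It follows that such a recursion, when recurrent, has a unique invariant Radon measure, given by ratios of ergodic sums from any starting point.

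As the main application, we prove that the critical recursion is recurrent whenever its coefficients have logarithmic moments of order two, which answers the question under this condition. Examples include degenerate linear stochastic differential equations at their stability threshold.
\end{abstract}

\noindent\textit{AMS classification}: 60J05, 60B20, 60G50, 37A40.

\section{Introduction and motivations}

The affine recursion is the basic model of a linear system with random coefficients (see~\cite{BDM}). Its long-time behaviour is governed by the top Lyapunov exponent $\gamma$ of its matrices. When $\gamma<0$, two trajectories driven by the same coefficients approach each other exponentially fast, and this gives a unique invariant distribution. In the \emph{critical case} $\gamma=0$, a non-degenerate recursion has no invariant distribution~\cite{BP}, and one looks instead for invariant Radon measures. This paper is about their uniqueness.

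Let $\mu$ be a probability measure on the group of invertible affine maps $g(x)=A_gx+B_g$ of $\R^d$. Let $g_n=(A_n,B_n)$, $n\ge1$, be independent with law $\mu$, and set
\[
G_n=g_n\circ\dots\circ g_1,\qquad M_n=A_n\cdots A_1,\qquad X_n^x=G_n(x).
\]
The Markov chain $(X_n^x)$ has the Feller kernel $Pf(x)=\ES f(X_1^x)$. A Radon measure $m$ is \emph{invariant} if $mP=m$. The \emph{duplicated system} is
\[
\begin{cases}X_n^x=A_nX_{n-1}^x+B_n,\\ X_n^y=A_nX_{n-1}^y+B_n,\end{cases}
\qquad\text{so that}\qquad X_n^x-X_n^y=M_n(x-y).
\]
We call the recursion \emph{transient} if, for every $x$, $|X_n^x|\to\infty$ a.s. We call it \emph{recurrent} if there is $R>0$ such that a.s., for every $x$, $|X_n^x|\le R$ for infinitely many $n$.

Let $\Gamma$ be the set of finite products of elements of the support of $\mu$, including the identity. We use three assumptions.

\medskip
\noindent$\SI$ \emph{Strong irreducibility}: no finite nonempty family of subspaces, each different from $\{0\}$ and $\R^d$, is permuted by all the $A_g$, $g\in\Gamma$.

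\noindent$\NF$ \emph{No fixed point}: no point of $\R^d$ is fixed by all $g\in\Gamma$.

\noindent$\NI$ \emph{No isometric structure}: no Euclidean norm is preserved by all the $A_g$, $g\in\Gamma$.

\medskip
\pt\emph{Existence of an invariant measure.} Recurrence implies existence~\cite{Lin}. For $d=1$ and $\gamma=0$, recurrence was proved by Babillot, Bougerol and Elie~\cite{BBE} under logarithmic moments of order $2+\varepsilon$; finer criteria on the line are given in~\cite{AI}. Brofferio, Peign\'e and Pham~\cite{BPP} treated a class of matrices with non-negative entries. Aoun, Brofferio and Peign\'e~\cite{ABP} then proved recurrence for several classes, including invertible matrices which are strongly irreducible and proximal, under logarithmic moments of order larger than two. Their work is the closest to the present one.

\pt\emph{Uniqueness of the invariant measure.} No density is assumed for $\mu$, so the theory of Harris chains does not apply. On the line, uniqueness was obtained in~\cite{BBE} from \emph{local contractivity}: the distance between two trajectories tends to zero along the times at which one of them lies in a given compact set. Brofferio~\cite{Bro} proved this property without moment assumptions, and Benda made it the basis of a general theory (see~\cite{PW}). The method extends to similarities, and uniqueness is also known in the setting of~\cite{BPP}. To the best of our knowledge, the question has remained open for general invertible matrices.

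The difficulty is easy to locate. On the line, the duplicated system off the diagonal is a random walk on the affine group, and this walk is transient. When $d\ge2$, the matrices $M_n$ typically degenerate toward matrices of smaller rank. Then $G_n$ can leave every compact subset of the group while $(X_n^x,X_n^y)$ keeps returning to a compact set off the diagonal.

\smallskip
We take the viewpoint of the duplicated system from Lemaire, Pag\`es and Panloup~\cite{LPP}, and our argument resembles the one they use for diffusions. They read the distance between two copies driven by the same noise in a well-chosen scale, where it becomes a supermartingale. They prove confluence in this way, and they deduce uniqueness of the invariant distribution from the study of the duplicated system. Their multidimensional scales are functions of a Euclidean distance, and their criteria require a strictly negative integrated exponent and tightness. Neither is available at $\gamma=0$, so we need another scale.

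Section~\ref{sec:scale} constructs it from a measure on affine hyperplanes. In Section~\ref{sec:conf}, after some counterexamples, we prove that under $\SI$, $\NF$ and $\NI$ the duplicated system is either confluent or expanding (Theorem~\ref{thm:conf}). We deduce that the recursion is either transient or recurrent with a unique invariant Radon measure (Theorem~\ref{thm:uniq}). These results need no moment assumption.

Section~\ref{sec:crit} is devoted to the critical case. We prove recurrence under logarithmic moments of order two and without proximality, and hence existence and uniqueness of the invariant measure (Theorem~\ref{thm:crit}). We do not treat singular matrices, general reducible matrices, or the behaviour of the invariant measure at infinity.

\medskip
\noindent{\sc Notations.} $\bullet$ $|x|$ is the Euclidean norm, $\|A\|$ the operator norm and $A^*$ the transpose. The canonical basis is $(e_i)$, and $\mathbb B_r$ is the closed ball of radius $r$ centered at $0$.

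\noindent$\bullet$ The $g_n$ are the coordinates of the canonical product space, with filtration $(\mathcal F_n)$ and shift $\theta$. Almost surely $G_n\in\Gamma$ for every $n$. If $g\in\Gamma$ is a product of $j$ factors, then $G_j$ lies in any given neighbourhood of $g$ with positive probability.

\noindent$\bullet$ Assumption $\SI$ also holds for the transposed matrices. Since the span of an orbit is invariant, it implies that for all nonzero matrices $C,C'$ of suitable sizes
\begin{equation}\label{eq:irr}
\exists\, g\in\Gamma\quad\text{such that}\quad CA_gC'\neq0.
\end{equation}

\section{A scale for the duplicated system}\label{sec:scale}

\subsection{The one-dimensional case}

If $p$ is the scale function of a real diffusion, then $|p(X_t^x)-p(X_t^y)|$ is a non-negative local martingale. This is the starting point of~\cite[Theorem 1(b)]{LPP}. For random increasing maps of the line, the role of $p$ is played by the distribution function of a measure $\nu$ which is invariant for the inverse maps. The $\nu$-measure of the interval between the two trajectories is then a martingale. Martingales of this kind appear in~\cite{Bro} and~\cite{DKNP}.

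The interval is the set of points which separate the two trajectories. In higher dimension we replace points by hyperplanes, as in Crofton's formula.

\subsection{The multidimensional case}

The following lemma, proved in Appendix~\ref{app:alt}, sets aside a trivial situation.

\begin{lemma}\label{lem:alt}
Assume $\SI$ and $\NI$. Then $M_n\to0$ a.s., or the following holds.

\smallskip
\noindent$\EX$ There exist $h_k\in\Gamma$ and $t_k\to\infty$ such that $h_k/t_k$ converges to an affine map $x\mapsto \bar Ax+\bar B$ with $\bar A\ne0$.
\end{lemma}

Let $\cH=S^{d-1}\times\R$. We identify $\ell=(\xi,s)\in\cH$ with the affine function $\ell(x)=\xi\cdot x+s$, that is, with an oriented hyperplane. Affine maps act continuously on the right by
\[
\ell\cdot g=\frac{\ell\circ g}{|A_g^*\xi|}=\frac{(A_g^*\xi,\ s+\xi\cdot B_g)}{|A_g^*\xi|}.
\]
Thus $Qf(\ell)=\int f(\ell\cdot g)\,\mu(dg)$ is a Feller kernel on $\cH$. For a Radon measure $\nu$ on $\cH$, we define
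\[
d_\nu(x,y)=\nu\big\{\ell\in\cH:\ \ell(x)\ell(y)<0\big\}.
\]
This is finite, because a separating hyperplane satisfies $|s|\le\max(|x|,|y|)$. To choose $\nu$, we use a classical fact (compare~\cite{Lin}), whose proof is recalled in Appendix~\ref{app:tech}.

\begin{lemma}\label{lem:exc}
Let $K$ be a Feller kernel on a locally compact second countable space. Suppose that $\varphi\ge0$ is continuous with compact support and that $\sum_kK^k\varphi>0$ everywhere. Then there is a Radon measure $\nu$ such that $\nu(\varphi)=1$ and $\nu K\le\nu$.
\end{lemma}

\begin{prop}\label{prop:scale}
Assume $\SI$ and $\EX$. There is a nonzero Radon measure $\nu$ on $\cH$ with $\nu Q\le\nu$. For all $x,y\in\R^d$, the sequence $d_\nu(X_n^x,X_n^y)$ is a non-negative supermartingale. In particular it is a.s.\ bounded.
\end{prop}

\begin{proof}
By~\eqref{eq:irr} and compactness of the sphere, there are a finite set $F\subset\Gamma$ and $c>0$ such that $\max_{f\in F}|\bar A^*A_f^*\xi|\ge c$ for every unit vector $\xi$. Given $\ell=(\xi,s)$, choose $f$ attaining this maximum. Then $\ell\circ f\circ h_k/t_k$ converges to the function
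\[
x\longmapsto(\bar A^*A_f^*\xi)\cdot x+\xi\cdot A_f\bar B.
\]
Hence $\ell\cdot(f\circ h_k)$ converges to a point of $S^{d-1}\times[-R_0,R_0]$, where $R_0=c^{-1}\max_{f\in F}|A_f\bar B|$.

Let $\varphi\ge0$ be continuous with compact support and equal to $1$ on this set. For every $\ell$ there is $g\in\Gamma$ with $\varphi(\ell\cdot g)>0$, so $\sum_kQ^k\varphi>0$ everywhere. Lemma~\ref{lem:exc} provides $\nu$.

Finally, $\ell$ separates $g(x)$ from $g(y)$ exactly when $\ell\cdot g$ separates $x$ from $y$. Therefore
\[
\int d_\nu\big(g(x),g(y)\big)\,\mu(dg)=d_{\nu Q}(x,y)\le d_\nu(x,y).\qedhere
\]
\end{proof}

\section{Confluence and uniqueness of the invariant measure}\label{sec:conf}

\subsection{Counterexamples}

None of the three assumptions can simply be dropped from the results below. Here all signs are independent and equiprobable.

\pt The maps $x\mapsto x\pm1$ satisfy $\SI$ and $\NF$, but not $\NI$. The recursion is recurrent, the distance between two trajectories is constant, and the counting measure of every coset of $\mathbb Z$ is invariant.

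\pt The maps $(x_1,x_2)\mapsto(x_1\pm1,\,x_2/2\pm1)$ satisfy $\NF$ and $\NI$, but not $\SI$. The recursion is recurrent and again has one invariant measure for each coset of $\mathbb Z$.

\pt The maps $x\mapsto e^{\pm1}x$ satisfy $\SI$ and $\NI$, but not $\NF$. The trajectory starting from $0$ is constant, and its distance to any other trajectory oscillates between $0$ and $\infty$.

\subsection{Confluence of the duplicated system}

\begin{theorem}\label{thm:conf}
Assume $\SI$, $\NF$ and $\NI$. Then exactly one of the following holds.

\smallskip
\noindent$(a)$ \emph{Confluence}: almost surely, for every $x\in\R^d$,
\[
\frac{\|M_n\|}{1+|X_n^x|}\longrightarrow0 .
\]
In particular $|X_n^x-X_n^y|=o(1+|X_n^x|)$ for all $x,y$.

\smallskip
\noindent$(b)$ \emph{Expansion}: for every $x\in\R^d$, almost surely, $\|M_n\|\to\infty$ and
\[
0<\liminf_n\frac{|X_n^x|}{\|M_n\|}\le\limsup_n\frac{|X_n^x|}{\|M_n\|}<\infty .
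\]
\end{theorem}

\begin{remark}
$\rhd$ Local contractivity holds in both cases. In case $(b)$ it holds trivially, since the recursion is transient.

\pt Under $\EX$, the two cases correspond to an infinite or a finite measure $\nu$ in Proposition~\ref{prop:scale}. For finite $\nu$ we use the martingale and rank arguments of Furstenberg and of Guivarc'h and Raugi (see~\cite{BL}). Under a first moment assumption, the existence of such finite measures is characterized in~\cite{AS}; we do not use this result.
\end{remark}

We record the limiting shapes of $G_n$ by matrices. Set $\hat x=(x,1)\in\R^{d+1}$, $W=\R^d\times\{0\}$ and
\[
\hat g=\begin{pmatrix}A_g&B_g\\0&1\end{pmatrix}.
\]
Let $\cL$ be the random set of cluster points of $\hat G_n/\|\hat G_n\|$. It is nonempty and compact, and its elements have the form
\[
\Pi=\begin{pmatrix}A_\Pi&B_\Pi\\0&c_\Pi\end{pmatrix}.
\]

\begin{lemma}\label{lem:stab}
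Assume $\SI$ and $\EX$. Almost surely, the following statements hold.

\noindent$(i)$ If $\Pi\in\cL$, if $\Pi'$ is a limit of positive multiples of matrices $\hat g$ with $g\in\Gamma$, and if $\Pi'\Pi\ne0$, then $\Pi'\Pi/\|\Pi'\Pi\|\in\cL$.

\noindent$(ii)$ If some $\Pi\in\cL$ has $A_\Pi\ne0$, then some $\Pi\in\cL$ has both $A_\Pi\neq0$ and $c_\Pi=0$.
\end{lemma}

The proof is in Appendix~\ref{app:tech}.

\begin{proof}[Proof of Theorem~\ref{thm:conf}]
The two cases exclude each other. If $M_n\to0$ a.s., then $(a)$ holds. By Lemma~\ref{lem:alt} we may thus assume $\EX$. Let $\nu$ be given by Proposition~\ref{prop:scale}.

\step{1} \emph{If $\nu(\cH)=\infty$, then $(a)$ holds.} Let $\Sigma$ be the set of $\xi\in S^{d-1}$ such that $\nu(O\times\R)=\infty$ for every neighbourhood $O$ of $\xi$. It is nonempty, by compactness of the sphere.

Take $\xi\in\Sigma$, take $g$ in the support of $\mu$, and let $O'$ be a neighbourhood of $A_g^*\xi/|A_g^*\xi|$. There are neighbourhoods $O$ of $\xi$ and $\mathcal V$ of $g$ such that every element of $\mathcal V$ maps $O\times\R$ into $O'\times\R$. Then
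\[
\nu(O'\times\R)\ge\nu Q(O'\times\R)\ge\mu(\mathcal V)\,\nu(O\times\R)=\infty .
\]
So the span of $\Sigma$ is invariant under the transposed matrices. By $\SI$, it equals $\R^d$.

We now work on the almost sure event where Lemma~\ref{lem:stab} holds and where $d_\nu(X_n^{Re_i},X_n^{-Re_i})$ is bounded in $n$ for every $i\le d$ and every integer $R$. We claim that $A_\Pi=0$ for every $\Pi\in\cL$.

Otherwise there is $\Pi\in\cL$ with $A_\Pi\ne0$ and $c_\Pi=0$. Along a subsequence we then have $r_n:=\|\hat G_n\|\to\infty$ and
\[
X_n^z/r_n\longrightarrow A_\Pi z+B_\Pi\qquad\text{for every }z\in\R^d.
\]
Choose $i$ with $A_\Pi e_i\ne0$, and then $\xi_0\in\Sigma$ with $\xi_0\cdot A_\Pi e_i\ne0$. For a large integer $R$, the set
\[
O=\big\{\xi\in S^{d-1}:\ R\,|\xi\cdot A_\Pi e_i|>|\xi\cdot B_\Pi|\big\}
\]
is an open neighbourhood of $\xi_0$. For each $\ell=(\xi,s)\in O\times\R$, along the subsequence,
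\[
\ell\big(X_n^{\pm Re_i}\big)/r_n\longrightarrow\xi\cdot B_\Pi\pm R\,\xi\cdot A_\Pi e_i .
\]
These two limits have opposite signs, so $\ell$ eventually separates the two trajectories. By Fatou's lemma, along the subsequence,
\[
\liminf d_\nu\big(X_n^{Re_i},X_n^{-Re_i}\big)\ge\nu(O\times\R)=\infty .
\]
This contradiction proves the claim.

The claim says that $\|M_n\|=o(\|\hat G_n\|)$. Since $\|\hat G_n\|\le\|M_n\|+|X_n^0|+1$, we get $\|M_n\|=o(1+|X_n^0|)$. Since $|X_n^x-X_n^0|\le\|M_n\||x|$, the same holds with $X_n^x$ in place of $X_n^0$, for every $x$.

\step{2} \emph{A finite $\nu$ charges no proper subspace.} From now on $\nu$ is finite, and we normalize it to a probability measure. Then $\nu Q=\nu$, because both sides have mass one.

Identify the space of all affine functions with $\R^{d+1}$, so that $\ell\circ g=\hat g^*\ell$. Let $\bar\nu$ be the image of $\nu$ in the associated projective space. It does not charge the line of constant functions, and it is the $\mu$-average of its images under the maps $\hat g^*$. We show that $\bar\nu(U)=0$ for every proper linear subspace $U$.

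Suppose not, and let $k\le d$ be the smallest dimension of a charged subspace. Distinct $k$-dimensional subspaces meet in a null set. Hence the largest mass of such a subspace is attained, and it is attained on a finite family $\mathcal U$. For $U\in\mathcal U$, the identity
\[
\bar\nu(U)=\int\bar\nu\big((\hat g^*)^{-1}U\big)\,\mu(dg)
\]
shows that $(\hat g^*)^{-1}U\in\mathcal U$ for $\mu$-almost every $g$. This is a closed condition on $g$, so $\Gamma$ permutes $\mathcal U$.

The spaces $\{\xi:(\xi,s)\in U\text{ for some }s\}$, $U\in\mathcal U$, are nonzero and are permuted by the $A_g^*$. By $\SI$, all of them equal $\R^d$. As $\dim U\le d$, it follows that $U=\{\ell:\ell(p_U)=0\}$ for a unique point $p_U$. The finitely many points $p_U$ are permuted by $\Gamma$. Their barycenter is then fixed, contrary to $\NF$.

\step{3} \emph{If $\nu$ is finite, then $(b)$ holds.} Let $\nu_n$ be the image of $\bar\nu$ under $\hat G_n^*$. Since $\hat G_{n+1}^*=\hat G_n^*\hat g_{n+1}^*$, this is a martingale of probability measures on a compact space. It converges weakly a.s.\ to some $\nu_\infty$ with $\ES\,\nu_\infty=\bar\nu$.

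Let $\Pi\in\cL$. By Step 2, $\bar\nu(\ker\Pi^*)=0$, so dominated convergence shows that $\nu_\infty$ is the image of $\bar\nu$ under $\Pi^*$. By Step 2 again, the smallest subspace carrying $\nu_\infty$ is the range of $\Pi^*$. Consequently \emph{all elements of $\cL$ have the same kernel $N$}, and hence the same rank $q$.

The identity $\ES\,\nu_\infty=\bar\nu$ has two consequences. First, a.s.\ $\nu_\infty$ does not charge the constants, so $A_\Pi\ne0$ for every $\Pi\in\cL$. Second, for fixed $x$, a.s.\ $\nu_\infty$ does not charge $\{\ell:\ell(x)=0\}$, so $\hat x\notin N$.

By Lemma~\ref{lem:stab}$(ii)$, some $\Pi_0\in\cL$ has its range in $W$. By~\eqref{eq:irr}, choose $f\in\Gamma$ with $A_{\Pi_0}A_fA_{\Pi_0}\ne0$. Lemma~\ref{lem:stab}$(i)$, applied with $\Pi'=\Pi_0\hat f$, shows that a multiple of $\Pi_0\hat f\Pi_0$ belongs to $\cL$. This matrix therefore has rank $q$, while its range is contained in $\Pi_0(W)$. Thus $\Pi_0(W)=\Pi_0(\R^{d+1})$, that is,
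\[
\R^{d+1}=W+N.
\]
Every $\Pi\in\cL$ vanishes on $N$ and maps $W$ into $W$. So $c_\Pi=0$ on $\cL$, which means that $\|\hat G_n\|\to\infty$. Finally, $\|A_\Pi\|$ and $|\Pi\hat x|$ are continuous and positive on the compact set $\cL$. Hence $\|M_n\|$ and $|X_n^x|$ are both of the order of $\|\hat G_n\|$, and $(b)$ follows.
\end{proof}

\subsection{Uniqueness of the invariant measure}

\begin{theorem}\label{thm:uniq}
Assume $\SI$, $\NF$ and $\NI$. The recursion is either transient or recurrent. If it is recurrent, then:

\smallskip
\noindent$(a)$ There is a nonzero invariant Radon measure $m$, unique up to a positive factor.

\smallskip
\noindent$(b)$ Almost surely, for every $x\in\R^d$ and all $f,\psi\in C_c(\R^d)$ with $m(\psi)\ne0$,
\[
\frac{\sum_{k<n}f(X_k^x)}{\sum_{k<n}\psi(X_k^x)}\longrightarrow\frac{m(f)}{m(\psi)} .
\]
\end{theorem}

\begin{remark}
$\rhd$ The passage from local contractivity to uniqueness is due to~\cite{BBE} and Benda (see~\cite{PW}). We include a proof, which is short under the strong form of confluence obtained above.

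\pt The proof only uses that the recursion is transient or satisfies Theorem~\ref{thm:conf}$(a)$. The theorem therefore also holds when $\R^d$ is a direct sum of invariant subspaces on each of which the three assumptions hold.
\end{remark}

We use Hopf's ratio ergodic theorem in the following form (see~\cite[Chapter 3]{Kre}). Let $T$ preserve a $\sigma$-finite measure and write $S_nf=\sum_{k<n}f\circ T^k$. Suppose that $\varphi\ge0$ is integrable and that $S_n\varphi\to\infty$ almost everywhere. Then, for integrable $f$, the ratio $S_nf/S_n\varphi$ converges almost everywhere to a finite limit $h_f$ with $\int h_f\varphi=\int f$.

\begin{proof}[Proof of Theorem~\ref{thm:uniq}]
\step{1} \emph{Dichotomy.} In case $(b)$ of Theorem~\ref{thm:conf} the recursion is transient. In case $(a)$, a.s.\ $r=\liminf_n|X_n^x|\in[0,\infty]$ does not depend on $x$. Since $X_n^0(\omega)=X_{n-1}^{g_1(0)}(\theta\omega)$, the variable $r$ is shift invariant, hence a.s.\ constant. The recursion is transient if $r=\infty$, and recurrent with $R=r+1$ otherwise. We assume the latter from now on.

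\step{2} \emph{Existence.} Fix $\varphi\in C_c(\R^d)$ with $\varphi\ge0$ and $\varphi=1$ on $\mathbb B_R$. Then $\sum_kP^k\varphi=\infty$ everywhere. Lemma~\ref{lem:exc} gives a Radon measure $m$ with $m(\varphi)=1$ and $mP\le m$. The measure $\eta=m-mP$ satisfies $\sum_{k<n}\eta(P^k\varphi)\le m(\varphi)$ for every $n$. Hence $\eta=0$.

\step{3} \emph{Uniqueness and ratio limits.} Let $m$ be any nonzero invariant Radon measure. Then $m(\varphi)>0$, since $m(\varphi)=m(P^k\varphi)$ for all $k$. The map $T(x,\omega)=(g_1(x),\theta\omega)$ preserves $m\otimes\PE$, and Hopf's theorem applies with $S_nf(x)=\sum_{k<n}f(X_k^x)$.

Let $\chi_j\in C_c(\R^d)$ be non-negative and equal to $1$ on $\mathbb B_j$. Choose a countable set $\mathcal D\subset C_c(\R^d)$ containing $\varphi$ and the $\chi_j$, such that each continuous function supported in $\mathbb B_j$ is a uniform limit of elements of $\mathcal D$ supported in $\mathbb B_{j+1}$. For almost every $\omega$, there is a point $x$ at which $S_nf(x)/S_n\varphi(x)$ has a finite limit for every $f\in\mathcal D$.

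Fix such $\omega$ and $x$, let $y$ be arbitrary, and let $f\in\mathcal D$ be supported in $\mathbb B_j$. By confluence, $|X_k^x-X_k^y|\to0$ along the times at which one of the two points lies in $\mathbb B_j$. By uniform continuity of $f$, there are $\varepsilon_k\to0$ such that, for large $k$,
\[
|f(X_k^x)-f(X_k^y)|\le\varepsilon_k\,\chi_{j+1}(X_k^x).
\]
Since $S_n\chi_{j+1}(x)=O(S_n\varphi(x))$ and $S_n\varphi(x)\to\infty$, we obtain
\[
S_nf(y)-S_nf(x)=o\big(S_n\varphi(x)\big).
\]
This also applies to $\varphi$. Thus, almost surely, $S_nf(y)/S_n\varphi(y)$ converges for every $y$ to a limit $H_f$ which does not depend on $y$.

As in Step 1, $H_f$ is shift invariant, hence constant. The identity $\int h_f\varphi=\int f$ gives $H_f=m(f)/m(\varphi)$. But $H_f$ is defined without reference to $m$, and $\mathcal D$ determines Radon measures. This proves $(a)$. Uniform approximation, with errors bounded by small multiples of $\chi_{j+1}$, extends the convergence to all $f\in C_c(\R^d)$. Taking quotients gives $(b)$.
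\end{proof}

\section{Application to the critical recursion}\label{sec:crit}

\subsection{Setting and background}

We introduce the moment assumption
\[
\mathbf{(M_2)}\qquad \ES\Big[\big(\log^+\|A_1\|+\log^+\|A_1^{-1}\|+\log^+|B_1|\big)^2\Big]<\infty .
\]
The top Lyapunov exponent $\gamma=\lim_n\frac1n\log\|M_n\|$ then exists a.s. The only result on random matrices that we use in the proofs is the following.

\begin{prop}\label{prop:clt}
Assume $\SI$, $\NI$, $\mathbf{(M_2)}$ and $\gamma=0$. Then $n^{-1/2}\log\|M_n\|$ converges in law to $\sigma\mathcal N$, where $\mathcal N$ is a standard normal variable and $\sigma>0$.
\end{prop}

When the matrices $A_g$, $g\in\Gamma$, have unbounded image in $PGL_d(\R)$, this is the central limit theorem of Benoist and Quint~\cite[Theorem 1.1]{BQ}. Otherwise the normalized matrices $|\det A_g|^{-1/d}A_g$ lie in a compact group, and so preserve a Euclidean norm. In that case
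\[
\log\|M_n\|=\frac1d\sum_{k\le n}\log|\det A_k|+O(1).
\]
The summands are centered, and they are not identically zero by $\NI$. The classical central limit theorem then applies.

\subsection{Existence and uniqueness of the invariant measure}

\begin{theorem}\label{thm:crit}
Assume $\SI$, $\NF$, $\NI$, $\mathbf{(M_2)}$ and $\gamma=0$. Then the recursion is recurrent and the duplicated system is confluent in the sense of Theorem~\ref{thm:conf}$(a)$. There is a nonzero invariant Radon measure, unique up to a positive factor. It has infinite mass, and the ratio limits of Theorem~\ref{thm:uniq}$(b)$ hold.
\end{theorem}

\begin{remark}
$\rhd$ If $\gamma>0$, both cases of Theorem~\ref{thm:conf} give transience. If $\gamma<0$, there is an invariant distribution~\cite{BP}. Under the other four assumptions, the recursion is therefore recurrent if and only if $\gamma\le0$.

\pt The exponent $2$ in $\mathbf{(M_2)}$ cannot be lowered in general. Take $d=1$, let $\log A_1=\pm1$ with equal probabilities, and let $B_1>0$ be independent with $\PE(\log B_1>t)=t^{-\beta}$ for $t\ge1$, where $1<\beta<2$. Fix $\alpha\in(1/2,1/\beta)$. By the Borel--Cantelli lemma and Hoeffding's inequality, a.s.\ for large $n$,
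\[
\max_{k\le n}\log B_k\ge2n^\alpha\qquad\text{and}\qquad\max_{k\le n}|\log(A_n\cdots A_{k+1})|\le n^\alpha .
\]
Then $X_n^0\ge e^{n^\alpha}$, and the recursion is transient.

\pt To prove recurrence we use the concave scale $\sqrt{\log(1+|x|)}$. Concavity turns fluctuations into a negative drift, as in Lamperti's criterion and in the pseudo-scale functions of~\cite{LPP}. The drift is computed over a state-dependent number of steps, as in~\cite{MT}, so only upper bounds on $|X_n^x|$ are needed.
\end{remark}

\subsection{Proof of Theorem~\ref{thm:crit}}

\subsubsection{Preliminaries}

Set
\[
\zeta_n=\frac{\log\|M_n\|}{\sqrt n},\qquad\rho_n=\frac{\log(1+|X_n^0|)}{\sqrt n}.
\]
The next lemma adapts the inequalities of Ottaviani and Hoffmann-J{\o}rgensen to matrix norms.

\begin{lemma}\label{lem:max}
Under the assumptions of Theorem~\ref{thm:crit}, there are $C,c>0$ such that, for all $u>0$,
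\[
\sup_{n\ge1}\big[\PE(\zeta_n>u)+\PE(\rho_n>u)\big]\le\frac Cu,\qquad\limsup_{n\to\infty}\PE(\rho_n>u)\le Ce^{-cu}.
\]
\end{lemma}

\begin{proof}
Let $T_k=\log\|A_1\cdots A_k\|$, with $T_0=0$, and let $T_n^*=\max_{k\le n}T_k$. The variable $T_n/\sqrt n$ has the same law as $\zeta_n$, so these variables are tight.

\step{1} \emph{Tightness of $T_n^*/\sqrt n$.} By~\eqref{eq:irr} and compactness of the set of pairs of matrices of norm one, there are $J\ge0$ and $c_0,p>0$ such that, for all nonzero $d\times d$ matrices $C',C''$,
\begin{equation}\label{eq:insert}
\sum_{j=0}^J\PE\big(\|C'A_1\cdots A_jC''\|\ge c_0\|C'\|\|C''\|\big)\ge p .
\end{equation}
Choose $b>0$ such that $\PE(T_k\ge-b\sqrt k)\ge1/2$ for all $k\ge0$. Let $\tau$ be the first index $k$ with $T_k>u\sqrt n$. On $\{\tau=k\}$, for $k\le n$, write
\[
A_1\cdots A_{n+j}=(A_1\cdots A_k)(A_{k+1}\cdots A_{k+j})(A_{k+j+1}\cdots A_{n+j}).
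\]
The last two factors are independent of each other and of $\mathcal F_k$. The last one has the law of $A_1\cdots A_{n-k}$, whatever $j$ is. So~\eqref{eq:insert} gives, on $\{\tau=k\}$,
\[
\sum_{j=0}^J\PE\big(T_{n+j}\ge(u-b)\sqrt n+\log c_0\,\big|\,\mathcal F_k\big)\ge\frac p2 .
\]
Summing over $k$, we get
\[
\PE(T_n^*>u\sqrt n)\le\frac2p\sum_{j=0}^J\PE\big(T_{n+j}\ge(u-b)\sqrt n+\log c_0\big).
\]
The right-hand side tends to $0$ as $u\to\infty$, uniformly in $n\ge1$. Fix $u_0>0$ such that $\PE(T_n^*>u_0\sqrt n)\le1/2$ for all $n\ge1$.

\step{2} \emph{Tails.} Set $\tau_0=0$, and let $\tau_{i+1}$ be the first $k>\tau_i$ with $\log\|A_{\tau_i+1}\cdots A_k\|>u_0\sqrt n$. By the strong Markov property, $\PE(\tau_j\le n)\le2^{-j}$. If $\tau_j>n$ and $\log\|A_k\|\le t\sqrt n$ for all $k\le n$, where $t>0$, then submultiplicativity gives $T_n^*\le j(u_0+t)\sqrt n$. Hence
\begin{equation}\label{eq:tail}
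\PE\big(T_n^*>j(u_0+t)\sqrt n\big)\le2^{-j}+n\,\PE\big(\log\|A_1\|>t\sqrt n\big).
\end{equation}
Next, $X_n^0=\sum_{k\le n}A_n\cdots A_{k+1}B_k$ and $\log(n+1)\le\sqrt n$. Therefore
\[
\sqrt n\,\rho_n\le\sqrt n+\max_{1\le k\le n}\log\|A_n\cdots A_{k+1}\|+\max_{k\le n}\log^+|B_k| .
\]
The first maximum has the law of $T_{n-1}^*$. We deduce from~\eqref{eq:tail} that
\[
\PE\big(\rho_n>j(u_0+t)+t+1\big)\le2^{-j}+\varepsilon_n(t),
\]
where $\varepsilon_n(t)=n\PE(\log\|A_1\|>t\sqrt n)+n\PE(\log^+|B_1|>t\sqrt n)$. By $\mathbf{(M_2)}$, $\varepsilon_n(t)\le C/t^2$, and $\varepsilon_n(t)\to0$ as $n\to\infty$. Taking $t=j$, here and in~\eqref{eq:tail}, gives the first estimate. Taking $t=1$ gives the second.
\end{proof}

\subsubsection{Proof of Theorem~\ref{thm:crit}}

\step{1} \emph{A drift inequality.} Fix $\delta>0$, to be chosen below. For $x\neq0$ set
\[
L=\log(1+|x|),\qquad F(x)=\sqrt L,\qquad n=n(x)=\lceil\delta^2L^2\rceil,\qquad\delta_x=\sqrt n/L,
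\]
and let $F(0)=0$. Note that $\delta_x\to\delta$ as $|x|\to\infty$. Since $1+|X_n^x|\le2\max\big(\|M_n\|(1+|x|),\,1+|X_n^0|\big)$,
\[
\frac{F(X_n^x)}{F(x)}\le\Big(\frac{\log2}{L}+\max\big(1+\delta_x\zeta_n,\ \delta_x\rho_n\big)\Big)^{1/2}.
\]
By the first estimate of Lemma~\ref{lem:max}, the right-hand sides are uniformly integrable for $|x|\ge1$.

Every sequence with $|x|\to\infty$ has a subsequence along which $(\zeta_n,\rho_n)$ converges in law to a pair $(\sigma\mathcal N,\rho)$, where $\rho\ge0$ and $\PE(\rho>u)\le Ce^{-cu}$. Along it,
\[
\limsup\frac{\ES F(X_n^x)}{F(x)}\le\ES\sqrt{(1+\delta\sigma\mathcal N)^+}+\ES\Big[\sqrt{\delta\rho}\;\mathbf 1_{\{\delta\rho>1/2\}\cup\{\delta\sigma\mathcal N<-1/2\}}\Big].
\]
As $\delta\to0$, the first term equals $1-\delta^2\sigma^2/8+O(\delta^3)$. By the Cauchy--Schwarz inequality, the second is $O(e^{-c'/\delta})$ for some $c'>0$, uniformly over the possible joint laws. Since $\sigma>0$, we can fix $\delta$ so that the sum is bounded by a constant smaller than $1$. Hence there are $\kappa<1$ and $R\ge1$ such that
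\begin{equation}\label{eq:drift}
\ES\,F\big(X^x_{n(x)}\big)\le\kappa F(x)\qquad\text{whenever }|x|>R .
\end{equation}

\step{2} \emph{Recurrence.} Set $s_0=0$ and $s_{i+1}=s_i+n(X^x_{s_i})$, until the first index $\iota$ with $|X^x_{s_\iota}|\le R$. By~\eqref{eq:drift} and the strong Markov property,
\[
\sqrt{\log2}\;\PE(\iota>i)\le\ES\big[F(X^x_{s_i})\mathbf 1_{\{\iota>i\}}\big]\le\kappa^iF(x).
\]
So the chain reaches $\mathbb B_R$ a.s.\ from every point. By the Markov property it does so infinitely often. The recursion is not transient, and Theorems~\ref{thm:conf} and~\ref{thm:uniq} give recurrence, confluence, uniqueness and the ratio limits.

\step{3} \emph{Infinite mass.} Suppose that $m$ is a probability measure, and start the chain from an independent point of law $m$. Then $X_n$ has law $m$ for every $n$, so confluence implies that $\|M_n\|\to0$ in probability. This is impossible, since $\PE(\|M_n\|>1)\to1/2$ by Proposition~\ref{prop:clt}.\qed

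\subsection{Examples}

\subsubsection{A recursion with two maps}

Let $\lambda$ be the top Lyapunov exponent of the uniform law on
\[
U_1=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad U_2=\begin{pmatrix}0&-1\\1&0\end{pmatrix}.
\]
It is positive by Furstenberg's theorem (see~\cite{BL}). Let $\mu$ be uniform on the maps $x\mapsto e^{-\lambda}U_1x$ and $x\mapsto e^{-\lambda}U_2x+e_1$, so that $\gamma=0$.

The only line with a finite orbit under $U_1$ is $\R e_1$, and $U_2$ moves it. The first map fixes only the origin, which the second map moves. The matrix $U_1$ is not diagonalizable. Thus $\SI$, $\NF$ and $\NI$ hold, and Theorem~\ref{thm:crit} applies. Here every orbit is countable, and the matrices neither are similarities nor preserve a proper convex cone.

\subsubsection{Linear diffusions at the stability threshold}

Let $V_i(x)=C_ix+b_i$, $0\le i\le q$, be affine vector fields on $\R^d$. Consider the Stratonovich equation
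\[
dX_t=V_0(X_t)\,dt+\sum_{i=1}^qV_i(X_t)\circ dW_t^i,
\]
with transition semigroup $(P_t)$. We make no ellipticity or bracket assumption.

\begin{corollary}
Assume that the $C_i$ have no common nontrivial invariant subspace and are not all skew-symmetric for a common Euclidean structure. Assume also that the $V_i$ have no common zero, and that the linear part of the flow has top Lyapunov exponent $0$. Then $(P_t)$ has a nonzero invariant Radon measure, unique up to a factor, and its mass is infinite.
\end{corollary}

\begin{proof}
Let $\mu$ be the law of the affine flow at an independent exponential time of mean one. By the Stroock--Varadhan support theorem, its support contains the time-$t$ map of $V_0+\sum_iu_iV_i$ for all $t\ge0$ and $u\in\R^q$. By continuity in $t$, a finite family of subspaces permuted by the linear parts of these maps is preserved member by member. Differentiating at $t=0$ then gives $\SI$, $\NF$ and $\NI$.

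The $(d+1)\times(d+1)$ matrix of the flow and its inverse solve linear equations. The logarithms of their Hilbert--Schmidt norms are therefore It\^o processes with bounded coefficients, which gives $\mathbf{(M_2)}$. Sampling at Poisson times keeps the exponent equal to $0$.

By Theorem~\ref{thm:crit}, the kernel $P=\int_0^\infty e^{-t}P_t\,dt$ has an invariant Radon measure $m$ of infinite mass, unique up to a factor. Every $(P_t)$-invariant measure is $P$-invariant. Conversely, $mP_t=mPP_t\le e^tm$ is a nonzero $P$-invariant Radon measure, so it equals $a(t)m$ for some $a(t)>0$. The function $a$ is measurable and multiplicative, and $\int_0^\infty e^{-t}a(t)\,dt=1$. Hence $a\equiv1$.
\end{proof}

\appendix

\section{Proof of Lemma~\ref{lem:alt}}\label{app:alt}

Suppose first that the matrices $A_g$, $g\in\Gamma$, are unbounded. Their linear span $\mathcal A$ is an algebra acting irreducibly on $\R^d$. The form $(C,C')\mapsto\operatorname{Tr}(CC')$ is non-degenerate on $\mathcal A$. Indeed, its kernel is a two-sided ideal whose elements have powers of zero trace and are therefore nilpotent, and an irreducible matrix algebra has no nonzero nil ideal.

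Choose a basis $A_{f_1},\dots,A_{f_k}$ of $\mathcal A$ with $f_i\in\Gamma$. The numbers $\operatorname{Tr}(A_gA_{f_i})$ are linear coordinates of $A_g$, so they are unbounded. Hence some $h\in\Gamma$ has $|\operatorname{Tr}A_h|>d$, and $A_h$ has spectral radius $r>1$.

By the Jordan decomposition, $t_k=\|A_h^k\|$ is of the order of $k^pr^k$ for some integer $p\ge0$. Thus the translation part $\sum_{j<k}A_h^jB_h$ of $h^k$ is $O(t_k)$. A subsequence of $h^k/t_k$ converges, and the linear part of the limit has norm $1$. This is $\EX$.

Suppose now that $\|A_g\|\le C$ on $\Gamma$. We claim that $\inf_\Gamma\|A_g\|=0$. Otherwise $\log\|A_g\|$ is bounded on $\Gamma$. Multiply $\mu$ by a positive density so that $\mathbf{(M_2)}$ holds. This changes neither the support nor $\Gamma$. For the new law, $\log\|M_n\|$ is bounded and $\gamma=0$, which contradicts Proposition~\ref{prop:clt}.

So, for each $\varepsilon>0$, there is $j$ with $\PE(\|M_j\|<\varepsilon)>0$. Almost surely, some block of $j$ consecutive matrices has a product of norm less than $\varepsilon$. After this block, $\|M_n\|\le C^2\varepsilon$. Hence $M_n\to0$ a.s.\qed

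\section{Additional proofs}\label{app:tech}

\noindent\textbf{Proof of Lemma~\ref{lem:exc}.} Fix a point $z$. For $t\in[1/2,1)$, let $\nu_t$ be the multiple of $\sum_kt^kK^k(z,\cdot)$ such that $\nu_t(\varphi)=1$. Then $t\,\nu_tK\le\nu_t$, and so $\nu_t(K^j\varphi)\le2^j$.

On any compact set, some finite sum $\sum_{j\le J}K^j\varphi$ is bounded below by a positive constant, by continuity. Hence the measures $\nu_t$ are uniformly bounded on compact sets. Let $\nu$ be a vague limit along a sequence $t\uparrow1$. Then $\nu(\varphi)=1$. If $f\ge0$ is continuous with compact support, then $Kf$ is continuous and non-negative, so
\[
\nu(Kf)\le\liminf\nu_t(Kf)\le\lim\nu_t(f)/t=\nu(f).\qquad\qed
\]

\medskip
\noindent\textbf{Proof of Lemma~\ref{lem:stab}.} $(i)$ Affine maps act continuously on the set of matrices of norm one by $g\cdot\Pi=\hat g\Pi/\|\hat g\Pi\|$. Let $Z_n=\hat G_n/\|\hat G_n\|$, and fix a countable base of open sets. Consider the triples $(O,O',j)$, with $O,O'$ in the base and $j\ge1$, such that
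\[
\inf_{\Pi\in O}\PE(G_j\cdot\Pi\in O')>0.
\]
We apply L\'evy's conditional Borel--Cantelli lemma along each residue class modulo $j$. It shows that a.s., for every such triple, if $Z_n\in O$ infinitely often, then $Z_n\in O'$ infinitely often.

Now let $\Pi\in\cL$, let $g\in\Gamma$ be a product of $j\ge1$ factors, and let $O'$ be a basic neighbourhood of $g\cdot\Pi$. By continuity, some basic neighbourhood $O$ of $\Pi$ makes $(O,O',j)$ such a triple. Thus $g\cdot\Pi\in\cL$. Since $\cL$ is closed, $(i)$ follows.

\smallskip
\noindent$(ii)$ Let $\Pi\in\cL$ with $A_\Pi\ne0$. By~\eqref{eq:irr}, choose $f\in\Gamma$ with $\bar AA_fA_\Pi\ne0$. By $\EX$,
\[
\frac{\hat h_k\hat f}{t_k}\longrightarrow\Pi'=\begin{pmatrix}\bar A&\bar B\\0&0\end{pmatrix}\hat f .
\]
The matrix $\Pi'\Pi$ has last row zero, and its upper left block is $\bar AA_fA_\Pi\ne0$. We conclude by $(i)$.\qed

\end{document}
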